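\documentclass[english,12pt]{smfart}
\usepackage{smfthm,smfenum,amssymb}

\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Qpbar}{\overline{\mathbf{Q}}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\At}{\widetilde{\mathbf{A}}}
\newcommand{\Bt}{\widetilde{\mathbf{B}}}
\newcommand{\dcris}{\mathbf{D}_{\mathrm{cris}}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\EE}{\mathsf{E}}
\newcommand{\Vbar}{\overline{V}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\phi}{\varphi}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\title[Crystalline representations of large slope]
{The exact radius of constancy for crystalline representations of large slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

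\begin{abstract}
For odd $p$ and every weight $k$, we determine the largest disc around $a_p=0$ on which the reduction modulo $p$ of the crystalline representation $V_{k,a_p}$ is constant. This disc carries an integral family of representations, which gives congruences modulo all powers of $p$. We also construct such families, on explicit polydiscs, for every $p$, in every dimension and over every finite extension of $\Qp$.
\end{abstract}

\begin{altabstract}
Pour $p$ impair et tout poids $k$, nous d\'eterminons le plus grand disque centr\'e en $a_p=0$ sur lequel la r\'eduction modulo $p$ de $V_{k,a_p}$ est constante. Ce disque porte une famille enti\`ere de repr\'esentations. Nous construisons aussi de telles familles, sur des polydisques explicites, pour tout $p$, en toute dimension et sur toute extension finie de $\Qp$.
\end{altabstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

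\section{Introduction}

Fix a prime $p$, and let $v$ be the valuation of $\Qpbar$ with $v(p)=1$. We write $G_K$ for the absolute Galois group of a finite extension $K$ of $\Qp$. Our subject is the way in which the reduction of a crystalline representation of $G_K$ varies with its filtered $\phi$-module.

\subsection{Main results}

Let $k\geq2$, $h=k-1$ and $v(a)>0$. Let $D_{k,a}$ be the filtered $\phi$-module with basis $e_1,e_2$, with
\[ \phi(e_1)=p^he_2,\qquad \phi(e_2)=-e_1+ae_2, \]
and whose filtration has jumps $0$ and $h$, the line $\Fil^h$ being spanned by $e_1$. Define $V_{k,a}$ by $\dcris(V_{k,a}^*)=D_{k,a}$, and let $\Vbar_{k,a}$ be its semisimplified reduction.

Berger, Li and Zhu \cite{BLZ} proved that $\Vbar_{k,a}\simeq\Vbar_{k,0}$ if $v(a)>\lfloor(k-2)/(p-1)\rfloor$. Bergdall and Levin \cite{BL} obtained the bound $\lfloor h/p\rfloor$. Arsovski \cite{Ars} obtained $\lfloor h/(p+1)\rfloor+\lfloor\log_ph\rfloor$ when $p>3$ and $p+1\nmid h$. Gouv\^ea's computations \cite{Gou} suggest the bound $\lfloor h/(p+1)\rfloor$. For $p\geq11$, Liu, Truong, Xiao and Zhao \cite{LTXZ} proved that $v(a)$ is at most this number whenever $\Vbar_{k,a}$ is reducible and very generic (see \cite{Wan} for an extension of their local ghost theorem).

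We find the optimal bound. Write $h=(p+1)d+r$ with $0\leq r\leq p$, and set
\[ m(k)=\max\left\{d-v\binom hd,\ \max_{d<j\leq h/p}\left(\frac{h-1-(p-1)j}{2}-v\binom{h}{pj}\right)\right\}. \]

\begin{theo}\label{main}
Let $p$ be odd and let $m=m(k)$.
\begin{enumerate}
\item There is a continuous representation $\rho:G_{\Qp}\to\GL_2(\Zp[p^m][[X]])$ whose specialization at any $\alpha$ with $v(\alpha)>0$ is a lattice in $V^*_{k,p^m\alpha}$. Hence $\Vbar_{k,a}\simeq\Vbar_{k,0}$ if $v(a)>m$, and for $a,a'$ in this disc, $V_{k,a}$ and $V_{k,a'}$ have lattices which are isomorphic modulo $(a-a')/p^m$.
\item If $k\leq p+1$ then $m=0$. If $k\geq p+2$ then $m>0$, and there exists $a$ with $v(a)=m$ and $\Vbar_{k,a}\not\simeq\Vbar_{k,0}$.
\end{enumerate}
\end{theo}

One has $d-\log_ph\leq m(k)\leq d$, and $m(k)=d$ if and only if $p\nmid\binom hd$. By Kummer's theorem on carries, this last condition defines a set of weights of density zero. So the bound $\lfloor h/(p+1)\rfloor$ holds, but it is almost never optimal. The optimal bound need not be an integer: $m(2p+1)=1/2$, in agreement with \cite{Bre}.

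Our second result holds for every $p$, every dimension $n$ and every $K$. Let $\pi$ be a uniformizer of $K$ and let $K_0$ be its maximal unramified subfield. Let $E$ be a finite extension of $\Qp$ containing the conjugates of $K$, with ring of integers $\OO$. A filtered $\phi$-module with coefficients in $E$ has one filtration $\Fil_\tau$ for each embedding $\tau:K\to E$. We call it \emph{monomial} if it has an $E$-basis $(e_j)$ of eigenvectors for $K_0$ which splits every $\Fil_\tau$, and such that
\[ \phi(e_j)=c_je_{wj}\quad\text{with}\quad v(c_j)=h_{wj}\,v(\pi). \]
Here $w$ is a permutation, $h_{\tau,j}$ is the degree of $e_j$ for $\Fil_\tau$, and $h_j=\sum_\tau h_{\tau,j}$. These are the modules attached to direct sums of representations induced from crystalline characters of unramified extensions of $K$. The module $D_{k,0}$ is an example. Put
\[ \nu_j=\sum_{i\geq1}h_{w^ij}\,p^{-i},\qquad L=\bigoplus_j\pi^{-\lfloor\nu_j\rfloor}\OO e_j . \]
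In \ref{general} we define explicit lattices $L_\tau$. If $K$ is tamely ramified, $L_\tau$ is the component of $L$ on which $K_0$ acts through $\tau$.

\begin{theo}\label{main2}
Let $D_0$ be monomial of rank $n$. Let $g-1$ be a $K_0$-linear endomorphism of $L$ and $g_\tau-1$ an endomorphism of $L_\tau$, whose matrix entries are independent variables $X$. Let $D_X$ be $D_0$ with the Frobenius $g\phi$ and the filtrations $g_\tau\Fil_\tau$. Then $D_\alpha$ is admissible whenever all coordinates of $\alpha$ have positive valuation, and there is a continuous $\rho:G_K\to\GL_n(\OO[[X]])$ with $\dcris(\rho(\alpha))\simeq D_\alpha$ for all such $\alpha$.
\end{theo}

If $K$ is tamely ramified, conjugation by $g'$ shows that this covers the Frobenius $g\phi g'$ as well, for $g'$ of the same form as $g$. For example, take $K=\Qp$, $\phi(e_j)=e_{j+1}$ for $j<n$, $\phi(e_n)=p^he_1$, jumps $0,\dots,0,h$ with $\Fil^h=Ee_1$, and $g'(e_{i+1})=e_{i+1}+a_ie_1$. The characteristic polynomial of $\phi g'$ is $T^n-a_1T^{n-1}-\dots-a_{n-1}T-p^h$, and the reduction is constant on the polydisc
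\[ v(a_i)>\left\lfloor\frac{hp^i}{p^n-1}\right\rfloor-\left\lfloor\frac{h}{p^n-1}\right\rfloor\qquad(1\leq i<n). \]
For unramified $K$, families extending those of \cite{BLZ} were constructed by Dousmanis \cite{Dou} and by Yamashita and Yasuda \cite{YY}, and reductions were computed with Kisin modules by Guzman \cite{Guz}. We know of no earlier result of this kind for ramified $K$.

\subsection{Method of proof}

We start from Kisin's $\phi$-module over the open unit disc \cite{Kis}, written with infinite products as in \cite{BLZ,BL}. We make its Frobenius matrix integral by successive changes of basis, an idea used in \cite{Ked} and \cite{BL}. The difference is that we work on a single circle, and remove all positive powers of the variable. The result is not a Kisin module, so we recover the action of $G_K$ from the period matrix.

The exact radius comes from the choice of the circle and of a weighted norm on it. There are two obstructions to enlarging the disc. The first term of $m(k)$ is where the derivative of the family stops being zero modulo $p$. The other terms are where two binomial coefficients interact and create a pole in the periods. To turn these obstructions into a change of reduction, we use a theorem of Rozensztajn \cite{Roz}.

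\subsection{Plan of the article}

Chapter 2 gives a criterion for a family of filtered $\phi$-modules to come from an integral family of representations. Chapter 3 constructs the families, which proves theorem \ref{main2} and the first part of theorem \ref{main}. Chapter 4 proves optimality and draws a consequence for modular forms. Chapter 5 lists what we have not settled.

\section{Representations of $G_K$}

We keep the notation $K,K_0,\pi,E,\OO$. Let $e$ be the ramification index of $K$ and $\varpi$ a uniformizer of $E$. We view a matrix or a series over $K_0\otimes E$ as a tuple of such objects over $E$, indexed by the embeddings of $K_0$. The filtration $\Fil_\tau$ and the point $u=\tau\pi$ belong to the component $\tau|_{K_0}$.

\subsection{Crystalline representations}\label{cris}

Let $F=\mathbf{C}_p^\flat$. Choose a compatible system $\pi^\flat\in F$ of $p$-power roots of $\pi$, and normalize the valuation of $F$ by $v^\flat(\pi^\flat)=1$. Let $u=[\pi^\flat]$, and let $G_\infty\subset G_K$ be its stabilizer. For $s>0$ put
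\[ v_s\Big(\sum p^i[x_i]\Big)=\inf_i\,(i+s\,v^\flat(x_i)). \]
We extend $v_s$ to $\At=\OO\otimes_{\Zp}W(F)$ as a tensor product valuation. We extend it to matrices, and to power series in variables $X$, by taking the infimum over all coefficients. It is $G_K$-invariant and $v_s(\phi x)=v_{ps}(x)$. On Laurent series in $u$ it is the Gauss valuation of the circle $v(u)=s$. For a closed interval $I$, let $\Bt_I$ be the completion of $E\otimes W(\OO_F)[1/u]$ for the $v_s$ with $s\in I$.

If $\sigma\in G_K$, then $\sigma(u^j)=[\zeta]u^j$ for a compatible system $\zeta$ of $p$-power roots of unity. The $i$-th Teichm\"uller digit of $[\zeta]-1$ has valuation at least $ep^{1-i}/(p-1)$. Hence, for $s\leq1/e$ and any Laurent series $f$,
\begin{equation}\label{galois}
v_s(\sigma f-f)\geq v_s(f)+\frac{sep}{p-1}.
\end{equation}

From now on $1/pe<s<1/e$. Fontaine's element $t$ then has just one zero with radius in $[s,ps]$, the one which defines $\mathbf{B}_{\mathrm{dR}}$. Let $D$ be a filtered $\phi$-module with Frobenius matrix $P$. Fargues and Fontaine \cite[chapter 10]{FF} attach to it a vector bundle on their curve. This bundle has degree $0$ if $t_H(D)=t_N(D)$, it is trivial if and only if $D$ is admissible, and its space of sections is $V(D)=\Fil^0(\mathbf{B}_{\mathrm{cris}}\otimes D)^{\phi=1}$. Since $[s,ps]$ is a fundamental domain for $\phi$, a section is a column vector $\xi$ over $\Bt_{[s,ps]}[1/t]$ which lies in $\Fil^0(\mathbf{B}_{\mathrm{dR}}\otimes D)$ and satisfies $P\phi(\xi)=\xi$ over $\Bt_{[s,s]}$.

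A generic isomorphism between bundles of degree $0$ is an isomorphism. So if $t_H=t_N$, and some sections form a matrix which is invertible over $\Bt_{[s,s]}$, then $D$ is admissible and these sections are a basis of $V(D)$.

\subsection{Frames and lattices}

\begin{lemm}\label{lang}
If $A\in\GL_n(\At[[X]])$, there exists $Z\in\GL_n(\At[[X]])$ with $A\phi(Z)=Z$. Moreover:
\begin{enumerate}
\item If $v_{s'}(A)\geq s'r_-$ and $v_{s'}(A^{-1})\geq-s'r_+$ for $0<s'\leq s/p$, then $v_s(Z)\geq-sr_+/(p-1)$ and $v_s(Z^{-1})\geq sr_-/(p-1)$.
\item If $v_{s'}(A-1)\geq c>0$ for $0<s'\leq s/p$, then one can choose $Z$ with $v_s(Z-1)>0$.
\end{enumerate}
\end{lemm}

\begin{proof}
As $F$ is algebraically closed, $Z$ exists modulo $(\varpi,X)$ by Lang's theorem, and it lifts because $\phi-1$ is surjective on $F$. In case (2) we have $A\equiv1\bmod\varpi$, and we take $Z\equiv1\bmod\varpi$.

Work modulo $p^N$ and modulo the terms of degree $\geq N$, with the quotient valuations. There $\liminf_{s'\to0}v_{s'}(Z^{\pm1})\geq0$. Iterate $\phi(Z)=A^{-1}Z$ and $\phi(Z^{-1})=Z^{-1}A$ to pass from the radius $s/p^i$ to $s$. Letting $i$ and then $N$ tend to infinity gives (1). The same argument with $\phi(Z-1)=A^{-1}(Z-1)+A^{-1}-1$ gives $v_s(Z-1)\geq\min(c,v(\varpi))$ in case (2).
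\end{proof}

Let $D_X$ be a filtered $\phi$-module whose Frobenius matrix $P$ and filtrations depend polynomially on $X$, with $t_H=t_N$ at every point $\alpha$ with $v(\alpha)>0$. Here $v(\alpha)$ is the least valuation of a coordinate. Fix $\eps\geq0$. Consider a power series $W$ in $X$ whose coefficients are matrices of meromorphic functions on the annulus $s\leq v(u)\leq ps$, with poles of bounded order at the $\tau\pi$ and no other poles. We call $W$ a \emph{frame} if, whenever $v(\alpha)>\eps$, both $W$ and $W^{-1}$ converge at $\alpha$ on the two boundary circles, and for each $\tau$ the columns of $W(\alpha)$ lie in
\[ \textstyle\sum_i(u-\tau\pi)^{-i}\,\Fil^i_\tau D_\alpha[[u-\tau\pi]]. \]

\begin{prop}\label{crit}
Let $W$ be a frame and $A=W^{-1}P\phi(W)$. Assume that the coefficients of $A^{\pm1}$ converge on $0<v(u)\leq s$ and that $A$ satisfies the hypothesis of lemma \ref{lang}(1). Put $\Pi=WZ$ and $\rho(\sigma)=\Pi^{-1}\sigma(\Pi)$ for $\sigma\in G_K$.
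\begin{enumerate}
\item The entries of $\rho(\sigma)$ lie in $E[[X]]$. If $v(\alpha)>\eps$, then $D_\alpha$ is admissible and $\rho$ specializes to $V(D_\alpha)$.
\item If the coefficients of degree $\leq i$ of $W^{-1}\sigma(W)-1$ have valuation $v_s$ greater than $s(r_+-r_-)/(p-1)-v(\varpi)$, then the coefficients of degree $i$ of $\rho(\sigma)$ are integral.
\end{enumerate}
\end{prop}

\begin{proof}
By lemma \ref{lang}, the coefficients and the specializations of $Z^{\pm1}$ converge at radii $<s$. The relation $\phi(Z)=A^{-1}Z$ extends them to radii $\leq ps$. We have $P\phi(\Pi)=\Pi$, so by \ref{cris} the columns of $\Pi(\alpha)$ are a basis of $V(D_\alpha)$. Thus $\rho(\sigma)$ is a power series over the Banach algebra $\Bt_{[s,s]}$ all of whose values are constants. Its coefficients therefore lie in $E$.

For (2), write
\[ \rho(\sigma)=Z^{-1}\sigma(Z)+Z^{-1}\big(W^{-1}\sigma(W)-1\big)\sigma(Z). \]
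An entry $c$ of a coefficient of degree $i$ then satisfies $v_s(c-x)>-v(\varpi)$ for some $x\in\At$. If $c\notin\OO$, the leading Teichm\"uller digit of $c-x$ is a nonzero constant. This gives $v_s(c-x)\leq v(c)\leq-v(\varpi)$, a contradiction.
\end{proof}

If all the coefficients of $\rho$ are integral, then $\rho$ is continuous, because the specializations embed the compact ring $\OO[[X]]$ in a product.

\section{Families of $\phi$-modules}

\subsection{A normal form}\label{normal}

Let $\mathcal R$ be the ring of Laurent series which converge on the circle $v(u)=s$. For a matrix $M$ over $\mathcal R$, let $M_+$ be the sum of its terms of positive exponent in $u$, and $M_{\leq0}=M-M_+$. We write $\EE_{jj'}$ for the matrix units.

Let $\delta_j$ be rational numbers with $|\delta_j-\delta_{j'}|<1$. Let $A_0$ be a monomial matrix whose entry in position $(wj,j)$ is the product of a unit of $\OO$, of $u^{p\delta_j-\delta_{wj}}$ and of powers of the $1-\tau\pi/u$. Put $\Phi(M)=A_0\phi(M)A_0^{-1}$.

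Let $\Lambda_1,\Lambda_2,\dots$ be closed subgroups of $\mathrm{M}_n(\mathcal R)$ with $\Lambda_i\Lambda_{i'}\subset\Lambda_{i+i'}$, each stable under $M\mapsto M_+$ and $M\mapsto\Phi(M_+)$. We call a power series in $X$ \emph{adapted} if its constant term is $1$ and its coefficients of degree $i$ lie in $\Lambda_i$. Adapted series form a group.

\begin{lemm}\label{nf}
If $B$ is adapted, there are adapted series $Y=1+Y_+$ and $C=C_{\leq0}$ such that $B\,\Phi(Y)=YC$.

Let $U\in\GL_n(\OO[[X]])$ with $U(0)=1$. Assume that for $M\in\Lambda_i$, the coefficients of degree $i'$ of $\Phi(UM_+U^{-1})$ lie in $\Lambda_{i+i'}$. Then the same holds with $\Phi(UYU^{-1})$ in place of $\Phi(Y)$.
\end{lemm}

\begin{proof}
Give $cu^i\EE_{jj'}$ the valuation $v(c)+s(i+\delta_j-\delta_{j'})$. The factors $1-\tau\pi/u$ are units of valuation $0$. Apart from them, $\Phi$ multiplies $i+\delta_j-\delta_{j'}$ by $p$, and this number is positive for $i\geq1$. Hence $\Psi(M)=\Phi(M)_+$ is a strict contraction on matrices with positive exponents.

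In degree $i$, either equation reads $Y_i+C_i-\Phi(Y_i)=R_i$, where $R_i\in\Lambda_i$ is determined by the terms of lower degree. Its solution is
\[ Y_i=\sum_{l\geq0}\Psi^l\big((R_i)_+\big),\qquad C_i=\big(R_i+\Phi(Y_i)\big)_{\leq0}. \qedhere \]
\end{proof}

These formulas show that $Y$ and $C$ do not change when $s$ varies in an interval on which the coefficients of $B$ converge.

\subsection{Families in arbitrary dimension}\label{general}

Let $D_0$ be monomial. We use the basis $e'_j=\pi^{-\lfloor\nu_j\rfloor}e_j$, in which $\phi$ has matrix $P_0$. Put $Q_j=\prod_\tau(1-u/\tau\pi)^{h_{\tau,j}}$, and let $\Delta$ be the diagonal matrix with entries
\[ \Delta_j=(u/\pi)^{-\lfloor\nu_j\rfloor}\prod_{i\geq0}Q_{w^{-i}j}(u^{p^i})^{-1}. \]
This is a frame for $D_0$. Since $p\nu_j=h_{wj}+\nu_{wj}$, the matrix $A_0=\Delta^{-1}P_0\phi(\Delta)$ has the form required in \ref{normal}, with $\delta_j=\nu_j-\lfloor\nu_j\rfloor$. Its exponents $p\delta_j-\delta_{wj}$ are integers in $[0,p-1]$.

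In what follows, $\tau'$ runs over the embeddings which agree with $\tau$ on $K_0$. Let $c_\tau$ be the maximum of $0$ and of the $v(1-\tau\pi/\tau'\pi)$ for $\tau'\neq\tau$. The open discs $v(u/\tau\pi-1)>c_\tau$ are disjoint and do not contain $0$. Let $v_\tau$ be the Gauss valuation of such a disc. We define $L_\tau$ to be the lattice spanned by the $b_je'_j$ in the component of $\tau$, where
\[ v(b_j)=v_\tau(\Delta_j)=-\sum_{\tau'}h_{\tau',j}\min\big(c_\tau,\,v(1-\tau\pi/\tau'\pi)\big). \]
If $K$ is tamely ramified, then $c_\tau=0$ and $v(b_j)=0$.

\begin{proof}[Proof of theorem \ref{main2}]
We first correct $\Delta$ to fit the new filtrations. Let $\Gamma_\tau=\Delta^{-1}g_\tau^{-1}\Delta$. By the definition of $L_\tau$ we have $v_\tau(\Gamma_\tau)\geq0$. We construct $H=1+\sum_{i\geq1}H_i$, with $H_i$ homogeneous of degree $i$ in $X$, such that $\Gamma_\tau H$ is regular at $\tau\pi$ for each $\tau$. To do so, take the principal part at $\tau\pi$ of the degree $i$ term of $-(\Gamma_\tau-1)H$, which involves only $H_1,\dots,H_{i-1}$. Sum over $\tau$, and subtract the value of the sum at $u=0$. The result is $H_i$.

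Outside the disc around $\tau\pi$, the principal part of a function $f$ has valuation at least $v_\tau(f)$. By induction, $v_\tau(H)\geq0$ for all $\tau$ and $v_{s'}(H)\geq0$ for all $s'$. The identity $\Delta H=g_\tau\Delta(\Gamma_\tau H)$ bounds the orders of the poles and shows that $\Delta H$ is a frame for $D_X$. The matrix of $\phi$ in this frame is $BA_0$, where
\[ B=H^{-1}\,(\Delta^{-1}g\Delta)\,\Phi(H). \]

Let $\eps=c\,(1/e-s)$ for a large constant $c$, and $\Lambda_i=\{M:v_s(M)\geq-i\eps\}$. The map $\Phi$ turns an exponent $l\geq1$ into one which is at least $pl-(p-1)\geq l$, so $\Lambda_i$ is stable under $M\mapsto\Phi(M_+)$. Since $v_s(\Delta_j)$ is a multiple of $1/e-s$, the series $\Delta^{-1}g\Delta$ is adapted. The Taylor coefficient of $u^l$ in $H_i$ has valuation at least $-l/e$, and vanishes for $l=0$. Hence
\[ v_s(\Phi(H_i))\geq\min_{l\geq1}\big(s(pl-p+1)-l/e\big)=s-1/e, \]
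and $B$ is adapted.

Lemma \ref{nf} now gives a frame $W=\Delta HY$ in which $\phi$ has matrix $A=CA_0$. The series $C$ does not depend on $s$ and has no positive exponents. Letting $s$ tend to $1/e$, we get $v_{s'}(C^{\pm1})\geq0$ for all $s'<1/e$. Proposition \ref{crit} therefore applies with $r_-=0$ and $r_+=p-1$, and with the same $Z$ and $\rho$ for all $s$. By \eqref{galois}, the coefficients of degree $\leq i$ of $W^{-1}\sigma(W)-1$ have valuation at least $sep/(p-1)-i\eps$. This exceeds $s$ when $s$ is close to $1/e$, so $\rho$ is integral. As $\eps$ tends to $0$, every $\alpha$ with $v(\alpha)>0$ is covered.
\end{proof}

\subsection{Binomial coefficients}

From now on $p$ is odd. Let $b(j)=v\binom hj$, which is $+\infty$ for $j>h$. For $j\in\ZZ$ put
\[ n_j=(p+1)j-h,\qquad N_j=p(j-d)-r=n_j-(j-d). \]
Put $m_0=d-b(d)$, and for $j>d$ put
\[ m_j^+=j-\frac{n_j-1}2-b(j),\qquad m_j^-=j-\frac{n_j+1}2-b(pj). \]
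Then $m=m(k)$ is the maximum of $m_0$ and the $m_j^-$. When finite, $m_j^\pm$ lies in $(h-1)/2+\ZZ$. The case $n_j=1$ occurs only for $r=p$ and $j=d+1$, and then $m_j^\pm=m_0$. In all other cases $N_j\geq1$ and $m_j^-<d$. Together with $b(d)\leq\log_ph$, this gives the estimates for $m$ stated in the introduction.

With $n=n_j$, we have $\binom hj\binom jn=\binom h{pj}\binom{pj}n$, and so
\begin{equation}\label{pm}
m_j^+-m_j^-=v\binom{j-1}{n-1}-v\binom{pj-1}{n-1}.
\end{equation}
Thus $m_j^-\leq m_j^+$ if $n_j\leq p^{v(j)+1}$, with equality if $n_j\leq p^{v(j)}$.

\begin{lemm}\label{types}
Let $j=d+\ell$ with $\ell\geq1$. Assume that for one of the two signs, $m_j^\pm>m_0$ and $m_j^\pm\geq m_i^\pm$ for $d<i<j$. Then $\ell\leq p^{v(j)}$, $m_j^-\leq m_j^+$, and $j$ is of one of the following types:
\begin{itemize}
\item[(a)] $2\leq n_j\leq p^{v(j)}$, and $m_j^-=m_j^+$;
\item[(b)] $r=p-1$, $j=d+1$ is prime to $p$, $m_j^+=m_0+1/2$ and $m_j^-=m_j^+-v(d)$;
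\item[(c)] $p=3$, $r=2$, $d\equiv1\bmod3$, $j=d+2$, and $m_j^+=m_0+1/2=m_{d+1}^-$.
\end{itemize}
\end{lemm}

\begin{proof}
Write $n=n_j$ and $\mu=v(j)$. We have $n\geq2$ since $m_j^\pm>m_0$. For $0<l\leq p^{v(i)}$, the identity $\binom h{i-l}\binom{h-i+l}l=\binom hi\binom il$ gives
\begin{equation}\label{step}
b(i-l)-b(i)=v(i)-v(l)-v\binom{h-i+l}{l}.
\end{equation}
In particular $b(i-p^{v(i)})\leq b(i)$. If we had $\ell>p^\mu$, then taking $i=j$ or $i=pj$ would give $m^\pm_{j-p^\mu}>m_j^\pm$. Hence $\ell\leq p^\mu$.

Now apply \eqref{step} with $(i,l)=(j,\ell)$ or $(pj,N_j)$, noting that $pj-N_j=h-d$. For either sign we get $0<m_j^\pm-m_0\leq\ell+\mu-(n-1)/2$. So $n\leq2\ell+2\mu\leq p^{\mu+1}$, and $m_j^-\leq m_j^+$ by \eqref{pm}. Thus $m_j^+>m_0$ in both cases, and \eqref{step} gives more precisely
\begin{equation}\label{fine}
n\leq2\left(\ell+\mu-v(\ell)-v\binom{h-d}\ell\right).
\end{equation}
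As $n=(p+1)\ell-r$, we also have $(p-1)\ell\leq p+2\mu$.

If $\mu=0$, then $\ell=1$ and $n=2$. This is type (b), and the values of $m_j^\pm$ follow from \eqref{step} and \eqref{pm}. If $\mu\geq1$ and $p\geq5$, then $n\leq2\mu+2\lfloor(2\mu+5)/4\rfloor\leq5^\mu$, which is type (a).

Let $p=3$, so that $\ell\leq\mu+1$. If $\mu\geq3$, then $n\leq4\mu+2\leq3^\mu$. If $\mu=2$, then \eqref{fine} gives $n\leq8$. If $\mu=1$ and $n>3$, then $(\ell,r)$ is $(1,0)$, $(2,3)$ or $(2,2)$. In the first two cases $3$ divides $\binom{h-d}\ell$, which contradicts \eqref{fine}. The last case is type (c).
\end{proof}

\begin{coro}\label{sigma}
\begin{enumerate}
\item If $m>m_0$ or $r\neq p-1$, then $m_j^+\leq m$ for all $j>d$. Otherwise $m_j^+\leq m+1/2$ and $m_j^-\leq m-1/2$.
\item Assume $m>m_0$, and let $\Sigma^\pm=\{j>d:m_j^\pm=m\}$. Then $\emptyset\neq\Sigma^-\subset\Sigma^+$. If all elements of $\Sigma^+$ are of type (a), they have a common divisor $q$ which does not divide $d$, and does not divide $d+1$ if $r=p$.
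\end{enumerate}
\end{coro}

\begin{proof}
For (1), apply the lemma to an index which maximizes $m_j^+$, and note that $m_j^\pm\in1/2+\ZZ$ if $r=p-1$. In (2), the inclusion follows from (1) and the lemma. Let $j_1=\min\Sigma^+$ and $q=p^{v(j_1)}$. Any other $j\in\Sigma^+$ has $0<j-j_1<p^{v(j)}$, so $v(j)>v(j_1)$. Finally $0<j_1-d<n_{j_1}\leq q$, and $j_1\neq d+1$ if $r=p$.
\end{proof}

\subsection{The $2$-dimensional family}\label{two}

We take $K=\Qp$, $\pi=-p$, $E=\Qp(p^m)$ and $a=p^mX$. Set
\[ s=\frac{p+1}{2p},\qquad\theta=\frac r{p+1},\qquad\gamma=\frac{p-r}{2p}=\frac12-s\theta. \]
Let $U^+(x)=1+x\EE_{12}$ and $U^-(z)=1+z\EE_{21}$. The Frobenius matrix of $D_{k,a}$ is $P=P_0U^+(ap^{-h})$, where $P_0$ is that of $D_{k,0}$. Let $\lambda=\prod_{i\geq0}(1+u^{p^{2i}}/p)$ and $\Delta=\diag\big(u^d(p\lambda)^{-h},\phi(\lambda)^{-h}\big)$. Then $\Delta$ is a frame, and
\[ A_0=\Delta^{-1}P_0\phi(\Delta)=u^{pd}\begin{pmatrix}0&-u^r\kappa\\1&0\end{pmatrix},\qquad\kappa=(1+p/u)^h. \]
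This has the form required in \ref{normal}, with $\delta_2-\delta_1=\theta$. The map $\Phi$ applies $\phi$ to the diagonal entries and exchanges them, and
\[ \Phi(f\EE_{12})=-u^{-r}\kappa^{-1}\phi(f)\EE_{21},\qquad\Phi(f\EE_{21})=-u^r\kappa\,\phi(f)\EE_{12}. \]

Write $(\lambda/\phi(\lambda))^h=(1+u/p)^h\omega$, so that $\omega\in1+(u^p/p)\Zp[[u^p/p]]$. We have $\Delta^{-1}U^+(ap^{-h})\Delta=U^+(x+y)$, where
\[ x=a\omega\sum_{j\leq d}\binom hjp^{-j}u^{j-d},\qquad y=a\omega\sum_{j>d}\binom hjp^{-j}u^{j-d}. \]
Hence in the frame $\Delta U^+(-x)$ the matrix of $\phi$ is
\[ U^+(x)A_0U^+(\phi(y))=U^+(x)U^-(z)A_0,\qquad z=-u^{-r}\kappa^{-1}\phi(y). \]

A \emph{monomial} is a matrix $cu^i\EE_{jj'}$, with $c\in\Qp$ if $j=j'$ and $c\in p^m\Qp$ otherwise. Its \emph{weight} is $v(c)+si+(j'-j)\gamma$. Let $\Lambda^0$ be the closed ring spanned by the monomials of weight $\geq0$. The scalar $p/u$ has weight $(p-1)/2p\geq1/3$, and $\omega-1$ and $\phi(\omega)-1$ have weight $\geq1$. The matrices
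\[ \xi_j=p^{(n_j-1)/2}u^{-N_j}\EE_{12},\qquad\eta_j=p^{-(n_j-1)/2}u^{N_j}\EE_{21} \]
have weight $0$.

Leave aside the factors $X$, $\omega$, $\phi(\omega)$ and $\kappa^{-1}$. The terms of $x\EE_{12}$ and $z\EE_{21}$ are then as follows, up to units.
\begin{itemize}
\item The term of index $j>d$ in $z\EE_{21}$ is $p^{m-m_j^+}\eta_j$.
\item The term of index $d$ in $x\EE_{12}$ is $p^{m-m_0}\EE_{12}$. For $j>d$, the term of index $h-pj$ is $p^{m-m_j^-}\xi_j$.
\item Every other term of $x$, of index $i-1$ say, is the term of index $i$ multiplied by $\frac{i}{h-i+1}\cdot\frac pu$, and $p\nmid h-i+1$.
\end{itemize}
So all the terms of $x\EE_{12}$ have weight $\geq0$. The term of index $0$ gives $m\geq sd-\gamma$. Hence $m>0$ if $d\geq1$, while $m=0$ if $d=0$.

Now consider a monomial of exponent $i\geq1$. Its image under $\Phi$ is a monomial times a power of $\kappa$. The weight increases by at least $(p-1)s>1$, unless the monomial is in position $(1,2)$. In that position the image is a multiple of $\kappa^{-1}\eta_{d+i}$, and the weight increases by
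\[ g_i=\frac{p-1}{2p}\big((p+1)i-r\big)-1>-1. \]
We have $g_i>0$, except when $i=1$ and $r\geq p-1$, and except that $g_1=0$ for $(p,r)=(3,1)$. If $m>m_0$ or $r=p$, then $m\in(h-1)/2+\ZZ$, so monomials which are multiples of an $\eta_j$ have integral weight. It follows that $\Lambda^0$ is stable under $M\mapsto\Phi(M_+)$, unless $m=m_0$ and $r=p-1$.

When $m>m_0$ we need a smaller ring. We say that $k$ is \emph{special} if $p=3$, $r=2$ and $3\mid d$.

\begin{lemm}\label{order}
Assume $m>m_0$. There is a closed subring $\Lambda\subset\Lambda^0$, spanned by monomials and stable under $M\mapsto\Phi(M_+)$, which contains $X^{-1}x\EE_{12}$ and $X^{-1}z\EE_{21}$ and has the following properties.
\begin{enumerate}
\item If $c\EE_{12}$ or $c\EE_{21}$ lies in $\Lambda$, with $c$ a constant, then $v(c)>0$.
\item For $M\in\Lambda$, all terms of $\Phi(M_+)$ have positive weight, except possibly a multiple of $\eta_{d+1}$ when $k$ is special.
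\end{enumerate}
\end{lemm}

\begin{proof}
If $k$ is special, take $\Lambda=\Lambda^0$. In (1) we have $v(c)\in1/2+\ZZ$ and $v(c)\geq-\gamma=-1/6$. Property (2) holds because $g_i>0$ for $i\geq2$.

Otherwise let $\eps_1=\min(1,m-m_0+\gamma)$. We have $\eps_1>1/2$, and $\eps_1=1$ if $r=p$. Let $\Lambda$ be the closed $\Zp$-algebra generated by the monomials of weight $\geq\eps_1$, by the $\xi_j$ and $\eta_j$ for $j\in\Sigma^+$, and by $p/u$. If $p=3$, $r=2$ and $d\equiv1\bmod3$, we omit the generator $p/u$. By corollary \ref{sigma} and the list of terms above, $\Lambda$ contains $X^{-1}x\EE_{12}$ and $X^{-1}z\EE_{21}$. This remains true when $p/u$ is omitted. Indeed $3\mid h$ in that case, so $\kappa^{-1}-1$ has weight $\geq1$, and the factor $i/(h-i+1)$ is divisible by $3$ for $i=h-3j$.

Monomials of weight $\geq\eps_1$ satisfy (1) and (2), because $\eps_1>\gamma$ and $\eps_1+g_1>0$. Up to a unit, any other off-diagonal monomial of $\Lambda$ is $(p/u)^l\xi_j$ or $(p/u)^l\eta_j$, where $0\leq l\leq2$ and $j$ is an alternating sum of elements of $\Sigma^+$. We go through the ways in which (1) or (2) could fail.
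\begin{itemize}
\item The monomial $(p/u)^l\xi_j$ has exponent $0$. Then either $r=p$ and $j=d+1$, or $j=d$ and $l=r$. In the second case its coefficient has valuation $(r-1)/2$, so (1) fails only if $r\leq1$.
\item A constant in position $(2,1)$ has valuation at least $\gamma$. So (1) fails there only for $\eta_{d+1}$ with $r=p$.
\item The monomial $(p/u)^l\xi_j$ has exponent $1$, and $g_1\leq0$. Then $j=d$ and $l=r-1$. Its image has weight $(p-3)/2$, so (2) fails only if $p=3$.
\end{itemize}
If all elements of $\Sigma^+$ are of type (a), then $q\mid j$, and corollary \ref{sigma}(2) excludes these values of $j$. If not, then $r=p-1$, which leaves only the last case, with $p=3$ and $l=1$. Since $k$ is not special, lemma \ref{types} then gives $d\equiv1\bmod3$, and $p/u$ is not a generator.

This proves (1) and (2). The terms of $\Phi(M_+)$ then have weight $\geq1$, by the integrality noted above, so they lie in $\Lambda$.
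\end{proof}

\begin{proof}[Proof of theorem \ref{main}(1)]
We apply lemma \ref{nf} with all the $\Lambda_i$ equal to a single ring $\Lambda$.

If $m>m_0$, we take the ring of lemma \ref{order}. If $m=m_0$ and $r\neq p-1$, we take $\Lambda^0$. In both cases $B=U^+(x)U^-(z)$ is adapted. We obtain a frame $W=\Delta U^+(-x)Y$ in which $\phi$ has matrix $A=CA_0$.

If $m=m_0$ and $r=p-1$, we replace $\gamma$ by $\gamma-1/2=-s\theta$ in the definition of the weight, and let $\Lambda$ be spanned by the monomials of weight $\geq0$. Let $x_0=a\binom hdp^{-d}$, which is $X$ times a unit. By corollary \ref{sigma}(1), $B=U^+(x-x_0)U^-(z)$ is adapted. A monomial of $\Lambda$ with coefficient $c$ and exponent $i\geq1$ satisfies $v(c)+s(i+\theta)\geq0$. In whichever position we put $cu^i$, its image under $\Phi$ has weight at least $v(c)+sp(i-\theta)$, and $p(i-\theta)\geq i+\theta$ because $(p+1)\theta=p-1$. So the second form of lemma \ref{nf} applies, with $U=U^+(x_0)$. We obtain a frame $W=\Delta U^+(x_0-x)Y$ in which $\phi$ has matrix $A=CA_0U^+(x_0)$.

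In all cases, let $cu^{-i}$ be a term of an entry of $C^{\pm1}$. Then $v(c)\geq si-1/2$ and $v(c)\in\frac12\ZZ$. If $i\geq1$, this gives
\begin{equation}\label{cbound}
v(c)\geq\max(1/2,\,si/2).
\end{equation}
If $i=0$, then $v(c)\geq0$: this follows from $v(c)\in\ZZ$ when $m=m_0$, and from lemma \ref{order} when $m>m_0$. Hence $v_{s'}(C^{\pm1})\geq0$ for $s'\leq s/2$, and proposition \ref{crit} applies with $\eps=0$, $r_-=pd$ and $r_+=pd+r$.

The matrices $(\Delta^{-1}W)^{\pm1}$ have weight $\geq0$, so \eqref{galois} gives
\[ v_s\big(W^{-1}\sigma(W)-1\big)-\frac{sr}{p-1}\geq\frac{s(p-r)}{p-1}-|\gamma|. \]
The right side is $\geq0$ when $\gamma=(p-r)/2p$. In the remaining case it is $>-1$, and $E=\Qp$. So $\rho$ is integral.
\end{proof}

\section{Applications}

\subsection{Reduction modulo $p$}

We keep the notation of \ref{two}, and show that the disc $v(a)>m$ cannot be enlarged. Recall from \cite{Bre} that $\Vbar_{k,0}$ is absolutely irreducible if $r\neq0$, even on $G_\infty$, and is a sum of two distinct characters if $r=0$. Let $\Omega=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$.

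\begin{prop}\label{linear}
If $m=m_0$, there is a $\sigma\in G_{\Qp}$ such that the coefficient of $X$ in $\tr\rho(\sigma)$ is a unit.
\end{prop}

\begin{proof}
By \eqref{cbound}, $C\bmod p$ does not involve $u$. So modulo $(p,X^2)$, the matrix of $\phi$ is $(1+XC')A_0$ with $C'=(c_{jj'})\in\mathrm{M}_2(\Fp)$. If $r=p-1$, this holds after conjugating by $U^+(x_0)$, which replaces $C$ by $U^+(x_0)C$.

We claim that $c_{12}\neq0$. If $r=p-1$, the entry $(1,2)$ of $C$ has valuation at least $s\theta>0$, so $c_{12}$ is the reduction of $x_0/X$. If $r\neq p-1$, we use $C_1=(B_1+\Phi(Y_1))_{\leq0}$. The constant term in position $(1,2)$ is the unit $p^{m-d}\binom hd$ plus terms of weight $\geq1$, and these vanish modulo $p$. This proves the claim.

If $r=0$, then $c_{21}=0$ because $\gamma=1/2$. Up to a fixed twist, $\rho|_{G_\infty}\bmod(p,X^2)$ is unramified, and Frobenius acts by the inverse of $(1+XC')\Omega$. The trace of this inverse is $c_{12}X$, as required.

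Let $r\geq1$, and suppose that all traces are constant modulo $(p,X^2)$. By \cite{Car}, $\rho|_{G_\infty}\bmod(p,X^2)$ is then a trivial deformation. By Fontaine's equivalence \cite{Fon}, $C'=\Phi(M)-M$ for some matrix $M$ over $\Fp((u))$. Eliminating $M_{21}$ gives
\[ u^{-(p-1)r}\phi^2(M_{12})-M_{12}=c_{12}-u^rc_{21}. \]
The right side has order $0$ in $u$. The left side has positive order if $M_{12}$ does, and negative order otherwise. This is a contradiction.
\end{proof}

Thus when $m=m_0$, the congruences of theorem \ref{main} are also optimal: for $a,a'$ in the disc, the least valuation of a difference of traces is exactly $v(a-a')-m$.

Assume now that $m>m_0$. Since $\det B=1$, we have $\det C=\phi(\det Y)/\det Y$. Comparing exponents gives $\det C=\det Y=1$. Let $\beta\in1+X\Zp[[X]]$ be the coefficient of $u^0$ in $C_{11}$. By lemma \ref{order} and \eqref{cbound}, $C\equiv\diag(\beta,\beta^{-1})\bmod\varpi$.

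\begin{lemm}\label{pole}
The reduction of $\beta^{-1}$ in $\Fp[[X]]$ is not a polynomial.
\end{lemm}

\begin{proof}
Dropping the powers of $p$ embeds the quotient of $\Lambda^0$ by the elements of positive weight into $\mathrm{M}_2(\Fp[u^{\pm1}])$. By lemma \ref{order}(2), the equation $B\Phi(Y)=YC$ becomes
\[ U^+(X\bar x)\,U^-(X\bar z)=\overline Y\,\overline C,\qquad\bar x=\sum_{j\in\Sigma^-}x_ju^{-N_j},\quad\bar z=\sum_{j\in\Sigma^+}z_ju^{N_j}, \]
with $x_j,z_j\in\Fp^\times$. If $k$ is special, $\bar z$ may have an extra term in $\Fp[[X]]\,u$.

Let $(c_1,c_2)$ and $(y_1,y_2)$ be the first columns of $\overline C^{-1}$ and $\overline Y$. Then $c_1=y_1-X\bar xy_2$ and $X\bar zc_1+c_2=y_2$. Separating positive and nonpositive exponents gives
\[ c_1=(1+X^2\mathcal K)^{-1}1,\qquad\text{where}\quad\mathcal Kc=\big(\bar x\,(\bar zc)_+\big)_{\leq0}. \]
The coefficient of $u^0$ in $c_1$ is the reduction of $\beta^{-1}$.

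Suppose that $k$ is special. By lemma \ref{types}, $\Sigma^-$ consists of multiples of $3$, and $\Sigma^+\subset\Sigma^-\cup\{d+1\}$. So the $N_j$ for $j\in\Sigma^-$ lie in one class modulo $9$, which is not that of $N_{d+1}=1$. The term in $u^1$ of $\bar z$ contributes to $\mathcal Kc$ only through the constant term of $c$. Its contribution lies in the span of the $u^{-i}$ with $9\nmid i$, and this span is stable under $\mathcal K$. This term therefore has no effect on $\beta^{-1}$, and we delete it.

Let $N$ be the degree of $\bar x$ in $u^{-1}$. We claim that $\mathcal K$ is invertible on the span of $1,u^{-1},\dots,u^{1-N}$. If $\bar z$ has degree $N$, then $\mathcal K$ is a product of two triangular matrices with nonzero diagonal entries. Otherwise the largest element of $\Sigma^+$ is of type (c). Then $\Sigma^-=\{d+1\}$, $N=1$ and $\mathcal K1=x_{d+1}z_{d+1}\neq0$. This proves the claim. So $\beta^{-1}$ reduces to a rational function of $X$ which vanishes at infinity and equals $1$ at $0$.
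\end{proof}

\begin{prop}\label{diverge}
Assume $m>m_0$, and let $s<s_1<1$. There is a $\sigma\in G_{\Qp}$ such that the Taylor coefficients in $X$ of $J=\sigma(\Pi)\Pi^{-1}$ do not tend to $0$ for $v_{s_1}$.
\end{prop}

\begin{proof}
Choose a $(p^2-1)$-th root of $\pi^\flat$, and use it to define $\Theta=\diag(u^{-\delta_1},u^{-\delta_2})$. Let $\sigma\in G_\infty$ fix this root and induce the Frobenius on $\overline{\mathbf F}_p$. Put $T=\diag(\beta,1)$ and
\[ A'=\Theta^{-1}A\phi(\Theta)=\Theta^{-1}C\Theta\begin{pmatrix}0&-\kappa\\1&0\end{pmatrix}. \]
Any term $cu^{-i}$ of $\Theta^{-1}C\Theta$, where now $i\in\mathbf Q$, satisfies $v(c)\geq si-1/2$. Except for the diagonal constants it also satisfies $v(c)\geq1/2$, and hence $v(c)-s'i\geq1/2-s'/s$ for $s'<s/2$. As $s_1/p<s/2$, the valuation $v_{s'}(A'-T\Omega T^{-1})$ is bounded below by a positive constant for $s'\leq s_1/p$.

Choose $M\in\GL_2(W(\overline{\mathbf F}_p))$ with $\Omega\phi(M)=M$. By lemma \ref{lang}(2), we can take $Z=\Theta TMZ'$ with $v_{s_1}(Z'-1)>0$. The matrix $J$ does not depend on this choice. Write $\equiv$ for equality up to terms with $v_{s_1}>0$. Since $\sigma(M)=\Omega^{-1}M$, the matrix $J'=\Theta^{-1}\sigma(Z)Z^{-1}\Theta$ satisfies $J'\equiv T\Omega^{-1}T^{-1}$. In particular $J'_{21}\equiv-\beta^{-1}$.

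Let $Y^*=\Theta^{-1}Y\Theta$. Its second row is $\equiv(0,1)$: we have $v_{s_1}(Y^*_{21})\geq\gamma+s\theta=1/2$ and $v_{s_1}(Y_{22}-1)\geq s_1-s$. As $\det Y^*=1$, the entry $(2,1)$ of $Y^*J'Y^{*-1}$ involves only this row of $Y^*$, so it is $\equiv-\beta^{-1}$. Now $\sigma$ fixes $W=\Delta U^+(-x)Y$, and conjugation by $U^+(x)$ does not change the entry $(2,1)$. So $J_{21}$ is this entry times a unit which does not depend on $X$. Lemma \ref{pole} finishes the proof.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}(2)]
We saw in \ref{two} that $m>0$ if and only if $k\geq p+2$. Assume this, and suppose that $\Vbar_{k,a}\simeq\Vbar_{k,0}$ on the whole closed disc $v(a)\geq m$.

Let $\bar\rho$ be $\Vbar_{k,0}$ if $r\neq0$, and a nonsplit extension with this semisimplification if $r=0$. It has only scalar endomorphisms. Let $R$ be its crystalline deformation ring of weight $k$ and determinant $\det V_{k,0}$. By \cite[theorem A]{Roz}, the parameter $a$ identifies $R[1/p]$ with the ring of bounded analytic functions on the set of those $a$ for which $\Vbar_{k,a}\simeq\bar\rho^{\mathrm{ss}}$. Restrict the universal deformation to the closed disc and take its dual. We get a continuous representation $\mathcal V$ over a Tate algebra $S=E'\langle X\rangle$, which specializes to $V^*_{k,p^m\alpha}$ for all $v(\alpha)\geq0$.

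The traces of $\mathcal V$ are those of $\rho$, and their values have constant reduction on the closed disc. By the maximum principle, their nonconstant coefficients have positive valuation. If $m=m_0$, this contradicts proposition \ref{linear}.

Let $m>m_0$. All specializations of $\mathcal V$ are crystalline with the same weights. By \cite[th\'eor\`eme C]{BC} and \cite[\S1.1]{Bel}, $\dcris(\mathcal V)$ is then free of rank $2$ over $S$, it commutes with specialization, and the comparison map is an isomorphism over $S\widehat\otimes\mathbf B_{\max}$. The filtration has constant rank, so $\Fil^h$ is a direct summand. A generator $e_1$ of it and $e_2=p^{-h}\phi(e_1)$ form a basis, which specializes to the standard basis of $D_{k,a}$ up to a scalar.

Let $\Pi'$ be the period matrix of $\mathcal V$ in this basis. The matrix $\sigma(\Pi')\Pi'^{-1}$ depends neither on the basis of $\mathcal V$ nor on that scalar. It therefore agrees with $J$ at every $\alpha$ with $v(\alpha)>0$. As $1<ps_1<p$, its entries lie in $S\widehat\otimes\Bt_{[ps_1,ps_1]}$. The relation $J=P\phi(J)P^{-1}$ then shows that the Taylor coefficients of $J$ tend to $0$ for $v_{s_1}$. This contradicts proposition \ref{diverge}.
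\end{proof}

\subsection{Application to modular forms}

Let $f$ be a normalized newform of weight $k\geq2$ and of level prime to $p$, with $v(a_p(f))>0$. The restriction $V_f$ of its Galois representation to $G_{\Qp}$ is an unramified twist of some $V_{k,a}$ with $v(a)=v(a_p(f))$; see \cite[\S4.2]{BLZ}. Theorem \ref{main} therefore gives the following.

\begin{coro}
Let $p$ be odd. If $v(a_p(f))>m(k)$, then $\Vbar_f$ is an unramified twist of $\Vbar_{k,0}$. In particular, if $p+1\nmid k-1$ and $\Vbar_f$ is reducible, then $v(a_p(f))\leq m(k)$.
\end{coro}

For $p=3$ and $k=20$ we have $d=4$ and $m(k)=3$. The cusp form of level $1$ and weight $20$ has reducible reduction and $a_3=50652=3^3\cdot1876$, so it attains the bound.

\section{Open questions}

\begin{enumerate}
\item We have not determined the exact radius for $p=2$. Theorem \ref{main2} applies to that prime, but the estimates of \ref{two} use $p\geq3$. Is the radius still given by $m(k)$?
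\item We do not claim that the polydisc of theorem \ref{main2} is maximal. Theorem \ref{main} suggests that it can usually be enlarged by an amount which is logarithmic in the weights. What is the exact domain of constancy when $K\neq\Qp$ or $n>2$?
\item When $m(k)>m_0$, what is the exact modulus of congruence between $V_{k,a}$ and $V_{k,a'}$ inside the disc?
\end{enumerate}

\end{document}
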